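# The P=W identity for character stacks of reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be a smooth projective curve of genus at least two, and $G$ a connected complex reductive group. We prove the analogue for $G$ of Davison's stacky P=W conjecture. It expresses the weight filtration on the Borel–Moore homology of the stack of $G$-local systems through the Hitchin map on the stack of semistable $G$-Higgs bundles. The main step is a P=W theorem for the intersection cohomology of every stratum closure of the character variety, with coefficients in any local system of finite monodromy. We obtain it by placing the weights of the character variety on a complex of sheaves over the Hitchin base.

## 1. Introduction

**1.1.1.** Nonabelian Hodge theory identifies the moduli space $M_{\mathrm{Dol}}$ of $G$-Higgs bundles on $C$ with the character variety $M_{\mathrm B}$, as topological spaces. The *P=W conjecture* of de Cataldo–Hausel–Migliorini [dCHM] predicts that the perverse filtration $P$ of the Hitchin map then becomes the weight filtration $W$, with indices doubled. It is now known in many forms:

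1. For $\mathrm{GL}_r$ in coprime degree, by Maulik–Shen [MS], Hausel–Mellit–Minets–Schiffmann [HMMS] and Maulik–Shen–Yin [MSY].
2. For $\mathrm{SL}_r$ in coprime degree, where composite rank is treated in [OAI].
3. For reductive groups on punctured curves with generic local monodromy, by Su [Su].
4. For the intersection cohomology of singular character varieties. This *PI=WI conjecture* [dCMa, FM] is treated for connected reductive groups by Fu [Fu].

**1.1.2.** For enumerative purposes, the natural object is the moduli *stack*, which remembers the automorphisms of strictly semistable objects. Davison [Dav] formulated a P=W conjecture for the Borel–Moore homology of the stacks for $\mathrm{GL}_r$. In that case, Davison–Hennecart–Schlegel Mejia [DHS] describe the homology in terms of the intersection cohomology of the moduli spaces of all ranks, which reduces the problem to PI=WI.

For other groups, Bu–Davison–Ibáñez Núñez–Kinjo–Pădurariu [BDIKP] decompose the homology into BPS cohomology groups. However, the summands to be considered are intersection complexes of arbitrary strata, with local systems as coefficients. The points of a stratum can have a disconnected structure group, so PI=WI for connected groups does not apply to them directly.

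**1.1.3.** Our main results are as follows. Write $M$ for the common topological space, and stratify it by stabilizer type. Let $S$ be a stratum of dimension $2m$, and $\mathcal L$ a local system on $S$ with finite monodromy. The complex $F=\mathrm{IC}(\bar S,\mathcal L)(m)$ is a Hodge module of weight $0$ for both algebraic structures. In Theorem 4.2.1, we prove that
$$
P_\ell H^*(M,F)=W_{2\ell}H^*(M,F)=W_{2\ell+1}H^*(M,F), \tag{1.1}
$$
where $P$ is centred at $0$. When $S$ is open and $\mathcal L$ is trivial, this is PI=WI, which we do not claim as new.

Now let $p$ denote the map from either stack to its moduli space. The two complexes $p_*\omega$, which compute Borel–Moore homology, are canonically isomorphic. Their perverse truncations define a filtration $L$, and the Hitchin map defines a filtration $P$ on each $\mathrm{Gr}^L_j$. In Theorem 5.2.1, we prove that
$$
P_\ell\,\mathrm{Gr}^L_jH^{\mathrm{BM}}_*(\mathcal M_{\mathrm{Dol}})
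=W_{j+2\ell}\,\mathrm{Gr}^L_jH^{\mathrm{BM}}_*(\mathcal M_{\mathrm B})
=W_{j+2\ell+1}\,\mathrm{Gr}^L_jH^{\mathrm{BM}}_*(\mathcal M_{\mathrm B}). \tag{1.2}
$$
This is the stacky P=W identity for $G$.

**1.1.4.** The proof uses none of the results listed in §1.1.1. We first show that, at large scale, the Hitchin map is determined by the growth rates of regular functions on $M_{\mathrm B}$. Preimages of compact subsets of the Hitchin base are therefore approximated by algebraic tubes at infinity, whose cohomology has a mixed Hodge structure. This grades the direct image on the Hitchin base by weights. We then compute the grading at the generic point of each support, using self-duality.

The link between the Hitchin map and non-archimedean valuations goes back to Katzarkov–Noll–Pandit–Simpson [KNPS]. It is central to the geometric P=W conjecture [Geo], and Chen–He [CH] study it for $\mathrm{SL}_2$. Our estimates adapt those of Mochizuki [Moc]; see also Sagman–Smillie [SS]. The idea of comparing complex and non-archimedean tubes is due to Berkovich [Ber]. Lemma 4.1.2 is a form of Ngô's freeness argument [Ngô], and Lemma 4.1.3 uses intersection forms as in de Cataldo–Migliorini [dCMi]. For $\mathrm{GL}_r$, the comparison of stacks through $\lambda$-connections is due to Hennecart [Hen].

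**1.1.5.** We only treat closed curves of genus at least two. We determine weights, and make no claim about Hodge types on the global cohomology.

**1.1.6.** The paper is organized as follows. In §2, we describe the moduli stacks, their strata, and the Hitchin map. In §3, we construct the weight grading over the Hitchin base. We prove (1.1) in §4 and (1.2) in §5. The analytic input, Theorem 3.1.2, is proved in Appendix A.

**1.1.7. Notations and conventions.** Cohomology has rational coefficients unless stated otherwise. Functors on sheaves are derived, and $\omega$ denotes the dualizing complex. We abbreviate *mixed Hodge structure* to MHS. We use Saito's mixed Hodge modules [Sai], with Tubach's $\infty$-categorical six operations and his extension to stacks [Tub].

## 2. Moduli stacks and their strata

In this section, we collect the geometry that we need. We fix a torsion element of $\pi_1(G)$, and only consider bundles of that topological type. Write $g\geq2$ for the genus of $C$.

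### 2.1. The moduli stacks

**2.1.1.** Let $\mathcal M_{\mathrm{Hod}}\to\mathbb A^1$ be the stack of semistable $G$-bundles with $\lambda$-connection. Its fibres over $0$ and $1$ are $\mathcal M_{\mathrm{Dol}}$ and $\mathcal M_{\mathrm{dR}}$. Let $\mathcal M_{\mathrm B}$ be the stack of $G$-local systems. Each stack has a good moduli space $p\colon\mathcal M\to M$, and $M_{\mathrm B}$ is affine.

We use the following results of Simpson [Sim92; Sim94, §9; Sim97, §4].

* The analytifications of $\mathcal M_{\mathrm{dR}}$ and $\mathcal M_{\mathrm B}$ are isomorphic.
* A polystable Higgs bundle has a harmonic metric, giving operators $D'$ and $D''$. The $\lambda$-connections $D''+\lambda D'$ define a continuous map
$$s\colon M_{\mathrm{Dol}}\times\mathbb C\to M_{\mathrm{Hod}}.$$
The map $s(-,0)$ is the identity, and $s(-,1)$ is a homeomorphism onto $M_{\mathrm{dR}}$.
* The polystable object $s(x,\lambda)$ has an automorphism group independent of $\lambda$.

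We identify $M_{\mathrm{Dol}}$ and $M_{\mathrm B}$ with a single topological space $M$.

**2.1.2. Local models.** For $x\in M$, let $H$ be the automorphism group, and $T$ the space of harmonic $1$-forms with values in the adjoint bundle. Then $T$ is a symplectic representation of $H$, with moment map $\mu$ given by the bracket.

**Proposition.** *Near the closed point $x$, each of $\mathcal M_{\mathrm{Dol}}$, $\mathcal M_{\mathrm{dR}}$ and $\mathcal M_{\mathrm B}$ is étale locally isomorphic to $[\mu^{-1}(0)/H]$. Near each closed point, $\mathcal M_{\mathrm{Hod}}$ is étale locally the product of such a model with $\mathbb A^1$, over $\mathbb A^1$. The charts are pulled back from étale charts of the good moduli spaces.*

*Proof.* We follow [Sim97, §9]. After rescaling $\lambda$, a closed point has the form $s(x,0)$ or $s(x,1)$. Let $\mathcal A^\bullet$ be the smooth forms with values in the adjoint bundle. Deformations over $\mathbb A^1$ are governed by the left-hand dg Lie algebra in
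$$
(\mathcal A^\bullet[\lambda],\,D''+\lambda D')\longleftarrow((\ker D')[\lambda],\,D'')\longrightarrow(H^\bullet[\lambda],\,0).
$$
Both arrows are $H$-equivariant quasi-isomorphisms, by the $D'D''$-lemma [Sim92, Lemma 2.2]. The miniversal deformation space is thus equivariantly a completion of $\mu^{-1}(0)\times\mathbb A^1$.

By [AHR], an equivariant isomorphism of miniversal spaces can be approximated by a common étale neighbourhood. By Luna's fundamental lemma, this can be shrunk to be pulled back from the good moduli spaces. Approximating to first order lets us use $\lambda$ as the coordinate on $\mathbb A^1$. Finally, $\mathcal M_{\mathrm B}$ has the same completions as $\mathcal M_{\mathrm{dR}}$. ∎

**2.1.3. Strata.** The *type* of $x$ is the pair $(\dim H,|\pi_0H|)$. A *stratum* is a connected component of a locus of constant type.

Write $T=T^H\oplus T'$. The local model is the product of $T^H$ with the model for $T'$, and the stratum through $x$ corresponds to $T^H\times\{0\}$. Hence the strata are smooth of even dimension, and the stratification is locally a product along each of them. By §2.1.1, the strata are the same for both algebraic structures.

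For a stratum $S$ of dimension $2m$ and a local system $\mathcal L$ on $S$ with finite monodromy, set
$$F(S,\mathcal L)=\mathrm{IC}(\bar S,\mathcal L)(m).$$
Here $\mathcal L$ has Hodge type $(0,0)$. This perverse sheaf is constructible for the strata, and is the same on both sides. On each side it underlies a pure Hodge module of weight $0$. An invariant positive definite form on $\mathcal L$ gives a polarization $F\otimes F\to\omega_M$.

### 2.2. The Hitchin map

**2.2.1.** Let $h\colon M_{\mathrm{Dol}}\to A$ be the Hitchin map, and $n=\dim A$. It is equivariant for scaling the Higgs field, and the weights on $A$ are positive. We use the following facts. The first two are from [dCFFM, Theorems A and C], and the third is from [Fal, DP].

* **(H1)** $M_{\mathrm{Dol}}$ is a normal, irreducible, quasi-projective variety of dimension $2n$, and $h$ is projective.
* **(H2)** A smooth commutative group scheme $\mathcal P\to A$, with connected fibres of dimension $n$, acts on $M_{\mathrm{Dol}}$ over $A$ with affine stabilizers. Its points act through automorphisms of the fibres of the stack. If $Z\subset A$ is irreducible and $a\in Z$ is general, the abelian part of $\mathcal P_a$ has dimension at least $\dim Z$.
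* **(H3)** Over a dense open subset of $A$, the map $h$ is smooth and its fibres are abelian varieties.

Scaling and the action of $\mathcal P$ preserve types, and hence strata.

For a complex $F$ on $M$, write $K_F=h_*F$. Define $P_\ell H^*(M,F)$ to be the image of $H^*(A,{}^p\tau_{\leq\ell}K_F)$. If $F=F(S,\mathcal L)$, then $K_F$ is a self-dual sum of shifted simple perverse sheaves, by the decomposition theorem.

**2.2.2. Lemma.** *Let $F=F(S,\mathcal L)$ and $a\in A$. Then $H^j(h^{-1}(a),F)=0$ for $j>0$, and $H^0(h^{-1}(a),F)$ has Hodge type $(0,0)$ for the Dolbeault structure. Consequently, a simple summand of ${}^p\mathcal H^\ell(K_F)$ whose support has dimension $e$ satisfies $|\ell|\leq e$.*

*Proof.* Let $S'$ be a stratum of dimension $2m'$. By scaling, $\bar S'$ has the cohomology of the projective variety $\bar S'\cap h^{-1}(0)$. On the Betti side $\bar S'$ is affine, so its cohomology vanishes above degree $2m'$. Thus $\dim(\bar S'\cap h^{-1}(0))\leq m'$. By scaling and semicontinuity, the same bound holds for $\bar S'\cap h^{-1}(a)$.

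If $S'\neq S$, then $F|_{S'}$ lies in degrees less than $-2m'$. Hence $H^j_c(S'\cap h^{-1}(a),F)=0$ for $j\geq0$. The contribution of $S$ is
$$H_c^{j+2m}(S\cap h^{-1}(a),\mathcal L)(m),$$
which vanishes for $j>0$ and has type $(0,0)$ for $j=0$.

Finally, a summand as in the statement has a non-zero stalk in degree $\ell-e$, so $\ell\leq e$. Self-duality gives $-\ell\leq e$. ∎

## 3. Weights over the Hitchin base

In this section, all Hodge structures refer to the algebraic structure $M_{\mathrm B}$.

### 3.1. Limits at infinity

**3.1.1.** Let $U=M_{\mathrm B}\times\mathbb G_{\mathrm m}$, with coordinate $t$ on the second factor. On the subset $\Omega\subset U$ where $|t|<1$, put
$$R=-\log|t|,\qquad \tau(x,t)=R^{-1}\cdot h(x)\in A.$$

Let $\mathcal S$ be the compact space of ultrafilters on the set $\Omega$ along which $t\to0$. For $u\in\mathcal S$ and a morphism $f\colon U\to\mathbb P^1$, define
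$$a(u)=\lim_u\tau\in A\cup\{\infty\},\qquad |f|_u=\lim_u|f|^{1/R}\in[0,\infty].$$
These are continuous functions of $u$.

**3.1.2. Theorem.** *If $|f|_u=|f|_{u'}$ for all $f\in\mathbb C[M_{\mathrm B}]$, then $a(u)=a(u')$.*

The proof is given in Appendix A.

### 3.2. Tubes

**3.2.1.** A *tube* is a pair $(X,Y)$, where $j\colon U\hookrightarrow X$ is a compactification and $Y\subset X\setminus U$ is Zariski closed. Let $\mathfrak F_Y$ be the filter on $U$ generated by the analytic neighbourhoods of $Y$. We write $(X',Y')\geq(X,Y)$ if the identity of $U$ extends to a morphism $X'\to X$ sending $Y'$ into $Y$.

For a compact subset $\Sigma\subset A$, let $\mathfrak F_\Sigma$ be the filter generated by the sets
$$\Omega(O,\varepsilon)=\{\tau\in O,\ |t|<\varepsilon\},\qquad O\supset\Sigma\text{ open},\quad 0<\varepsilon<1.$$
A tube is *adapted* to $\Sigma$ if $\mathfrak F_Y\subset\mathfrak F_\Sigma$. The adapted tubes form a directed set, as one sees by intersecting preimages in a common compactification.

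**3.2.2. Lemma.** *The filter $\mathfrak F_\Sigma$ is the union of the filters $\mathfrak F_Y$ of the adapted tubes.*

*Proof.* Fix an open set $O\supset\Sigma$. Consider the closed subsets
$$\mathcal S_0=\{a(u)\in\Sigma\},\qquad \mathcal S_1=\{a(u)\notin O\}$$
of $\mathcal S$. For $u\in\mathcal S_0$ and $u'\in\mathcal S_1$, Theorem 3.1.2 gives $f$ with $|f|_u\neq|f|_{u'}$. Since $|t|_u=|t|_{u'}=e^{-1}$, some $\psi=(f^kt^l)^{\pm1}$ satisfies $|\psi|_u<1<|\psi|_{u'}$.

Applying compactness first to $\mathcal S_0$ and then to $\mathcal S_1$, we obtain finitely many $\psi_{\alpha\beta}$ with these properties:

* For each $u\in\mathcal S_0$ and each $\alpha$, some $\beta$ has $|\psi_{\alpha\beta}|_u<1$.
* For each $u'\in\mathcal S_1$, some $\alpha$ has $|\psi_{\alpha\beta}|_{u'}>1$ for all $\beta$.

Choose $X$ on which $t$ and all $\psi_{\alpha\beta}$ extend to morphisms to $\mathbb P^1$, and put
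$$Y=\{t=0\}\cap\bigcap_\alpha\bigcup_\beta\{\psi_{\alpha\beta}=0\}.$$
Every ultrafilter in $\mathcal S_0$ converges to a point of $Y$, and no ultrafilter in $\mathcal S_1$ does.

If a neighbourhood of $Y$ did not belong to $\mathfrak F_\Sigma$, its complement would lie in an ultrafilter refining $\mathfrak F_\Sigma$. That ultrafilter would be in $\mathcal S_0$, a contradiction. So the tube is adapted.

If $\Omega(O,\varepsilon)$ did not belong to $\mathfrak F_Y$, its complement would lie in an ultrafilter converging to a point of $Y$. That ultrafilter would be in $\mathcal S_1$, again a contradiction. ∎

### 3.3. The weight grading

**3.3.1.** Let $F$ be a bounded complex of mixed Hodge modules on $M_{\mathrm B}$ that is constructible for the strata. Put $\tilde F=F\boxtimes\mathbb Q$ on $U$, and
$$\tilde K_F=\tau_*(\tilde F|_\Omega).$$
The complex $F$ is constant along orbits of $\mathbb R_{>0}$. The homeomorphism $(x,t)\mapsto(R^{-1}x,t)$ therefore gives
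$$\tilde K_F\simeq K_F\oplus K_F[-1]\,\zeta,$$
where $\zeta\in H^1(\mathbb G_{\mathrm m})$ is a generator, of weight $2$. Replacing $|t|<1$ by $|t|<\varepsilon$ does not change $\tilde K_F$.

Choose a norm on $A$ that is homogeneous for scaling, and let $B$ be its closed unit ball.

**3.3.2. Proposition.** *There is a decomposition $\tilde K_F\otimes\mathbb C=\bigoplus_w\tilde K^w_F$, natural in $F$. For compact sets $\Sigma'\subset\Sigma$, each finite-dimensional group $H^i(\Sigma,\Sigma';\tilde K_F)$ has a rational MHS whose weight filtration is split by this decomposition. Moreover:*

1. *Restriction maps are morphisms of MHS. So are the cup products induced by any pairing $F\otimes F'\to F''$ of complexes of Hodge modules.*
2. *The natural map $H^*(M_{\mathrm B},F)\otimes H^*(\mathbb G_{\mathrm m})\to H^*(\Sigma,\tilde K_F)$ is a morphism of MHS. It is an isomorphism for $\Sigma=B$.*
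3. *There is an isomorphism of MHS $H^*_c(M_{\mathrm B},F)\otimes H^*(\mathbb G_{\mathrm m})\simeq H^*(B,\partial B;\tilde K_F)$.*

*Proof.* Since $Y$ is compact, $R\Gamma(Y,j_*\tilde F)$ is the colimit of the sections of $\tilde F$ over the open members of $\mathfrak F_Y$. Lemma 3.2.2 gives
$$
R\Gamma(\Sigma,\tilde K_F)\simeq\operatorname*{colim}_{(X,Y)\text{ adapted to }\Sigma}R\Gamma(Y,j_*\tilde F). \tag{3.1}
$$
The right-hand side is built from the six operations. It therefore lifts to a functor of $\Sigma$ with values in the ind-completion of the derived $\infty$-category of MHS.

Deligne's splitting [Del] is an exact tensor functor from MHS to graded complex vector spaces. It splits $W$ and lifts the forgetful functor. Applying it, we write the functor $\Sigma\mapsto R\Gamma(\Sigma,\tilde K_F\otimes\mathbb C)$ as a direct sum indexed by $w$.

Complexes of sheaves on $A$ are equivalent to functors on compact subsets that vanish on $\varnothing$, satisfy Mayer–Vietoris, and are continuous under shrinking neighbourhoods [Lur, Theorem 7.3.4.9]. These conditions pass to direct summands. This gives the decomposition.

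Relative groups are likewise colimits of groups $H^*(Y,Y';j_*\tilde F)$. This gives their MHS, statement (1), and the first part of (2). The second part of (2) holds because $K_F$ is constant along orbits of $\mathbb R_{>0}$.

For (3), take a compactification $k\colon M_{\mathrm B}\hookrightarrow\bar M$, and $X=\bar M\times\mathbb P^1$. The tube $Y=\bar M\times\{0\}$ is adapted to $B$. The tube $Y'=(\bar M\setminus M_{\mathrm B})\times\{0\}$ is adapted to $\partial B$, since $\tau\to0$ on compact subsets of $M$ as $t\to0$.

The external product of $k_!F$ with the direct image of $\mathbb Q_{\mathbb G_{\mathrm m}}$ maps to $j_*\tilde F$, and vanishes on $Y'$. Its cohomology on $(Y,Y')$ is the left-hand side of (3), so we obtain a morphism of MHS. Topologically, this sends a class with compact support to the same class on $\tau^{-1}(B)$, for small $|t|$. It is an isomorphism by scaling. ∎

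**3.3.3. The trace.** The trace $h_*\omega_M\to\omega_A$, applied to the coefficient of $\zeta$, gives a morphism
$$\mathrm{tr}\colon\tilde K_{\omega_M}\longrightarrow\omega_A[-1].$$

**Lemma.** *The morphism $\mathrm{tr}$ vanishes on $\tilde K^w_{\omega_M}$ for $w\neq2$.*

*Proof.* Morphisms from $\tilde K^w_{\omega_M}$ to $\omega_A[-1]$ are dual to $H^1_c(A,\tilde K^w_{\omega_M})$. By Proposition 3.3.2(3), we have $H^1_c(A,\tilde K_{\omega_M})=H_0(M_{\mathrm B})\otimes\mathbb Q\zeta$, which has weight $2$. ∎

**3.3.4. Lemma.** *For every $a\in A$, the stalk $\mathcal H^1(\tilde K_{\mathbb Q})_a$ is pure of weight $2$.*

*Proof.* Put $I=\mathrm{IC}_M[-2n]$. By normality, $\mathbb Q\to I$ is an isomorphism on $\mathcal H^0$, so $\mathcal H^1(\tilde K_{\mathbb Q})$ injects into $\mathcal H^1(\tilde K_I)$. We prove the statement for the latter sheaf.

First, its weights are at most $2$. Let $U'\to U$ be a resolution. Then $\tilde I$ is a summand of the direct image of $\mathbb Q_{U'}$. For a tube $(X,Y)$, choose a compactification $j'\colon U'\hookrightarrow X'$ over $X$ with simple normal crossing boundary $\bigcup D_i$. Let $Y'$ be the preimage of $Y$. Then $H^1(Y,j_*\tilde I)$ embeds in the middle term of the exact sequence
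$$H^1(Y')\longrightarrow H^1(Y',j'_*\mathbb Q)\longrightarrow\bigoplus_iH^0(Y'\cap D_i)(-1).$$
The outer terms have weights at most $2$.

Next, let $a$ be as in (H3). The stalk of $\tilde K_I$ is the exterior algebra on its degree-one part, which has dimension $2n+1$. The fundamental class $\mathbb Q(2n)[4n]\to\omega_M$ is an isomorphism near $h^{-1}(a)$. By §3.3.3, the top exterior power therefore has weight $4n+2$. Hence every weight in degree one equals $2$.

It remains to see that $\mathcal H^1(\tilde K_I)$ has no non-zero section with nowhere dense support. By Lemma 2.2.2, a summand of $K_I$ with $e$-dimensional support lies in degrees at least $2n-2e$. So only summands with full support contribute in degrees $0$ and $1$. The one starting in degree $0$ is constant, by (H3). Those starting in degree $1$ contribute the underived direct image of a local system on a dense open set. Neither kind has such sections. ∎

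## 4. P=W on strata

We now compute the weight grading for $F=F(S,\mathcal L)$.

### 4.1. The generic point of a support

**4.1.1.** Let $Z\subset A$ be the support of a simple summand of $K_F$, and let $e=\dim Z$. Choose a general point $a\in Z$, and a small closed ball $\Delta$ about $a$ in a complex slice transverse to $Z$. Define
$$V_\ell=\operatorname{im}\bigl(H^{\ell-e}(\Delta,\partial\Delta;K_F)\to H^{\ell-e}(\Delta,K_F)\bigr),\qquad V=\bigoplus_\ell V_\ell .$$
Define $\tilde V_\ell=V_\ell\oplus\zeta V_{\ell-1}$ in the same way using $\tilde K_F$. It carries a Betti MHS by Proposition 3.3.2.

The displayed map is the map from costalk to stalk on the slice. It is an isomorphism on summands with support $Z$. It vanishes on the others, by the strict support conditions for intersection complexes. Thus $V_\ell$ is the stalk at $a$ of the part of ${}^p\mathcal H^\ell(K_F)$ with support $Z$. By Lemma 2.2.2, it vanishes for $|\ell|>e$.

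The space $V$ is a module over $H^*(h^{-1}(a))$. Cup product, the polarization of $F$ and the trace give perfect pairings
$$V_\ell\otimes V_{-\ell}\to\mathbb Q,\qquad \tilde V_\ell\otimes\tilde V_{1-\ell}\to\mathbb Q. \tag{4.1}$$
By §3.3.3, the second one pairs weight $w$ with weight $2-w$.

Fix an ample line bundle on $M_{\mathrm{Dol}}$, with first Chern class $\eta$.

**4.1.2. Lemma.** *The module $V$ is generated by $V_{-e}$ under multiplication by $H^1(h^{-1}(a))$.*

*Proof.* Let $\gamma$ be a loop at the identity of $\mathcal P_a$. Since $\mathcal P$ is smooth, $\gamma$ extends to a family of loops over a neighbourhood $O$ of $a$, which we may assume contains $\Delta$. We get a map
$$\alpha\colon S^1\times h^{-1}(O)\to h^{-1}(O)$$
over $O$ that preserves strata.

Replace $\gamma$ by a multiple that kills the monodromy of $\mathcal L$. Then $\alpha^*\mathcal L\simeq\mathrm{pr}^*\mathcal L$, by an isomorphism that is the identity at $1\in S^1$. It extends to the intersection complexes. Define an operator $\iota_\gamma$ of degree $-1$ by
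$$\alpha^*v=v+\sigma\cup\iota_\gamma v,$$
where $\sigma$ generates $H^1(S^1)$.

This operator acts on absolute and relative cohomology over $\Delta$, so it preserves $V$. It satisfies the graded Leibniz rule with the analogous operator on $H^*(h^{-1}(a))$. Since $\mathcal P$ is commutative, the operators $\iota_\gamma$ anticommute.

The fibre $h^{-1}(a)$ is connected, by (H1) and (H3). The number $\iota_{\gamma'}\iota_\gamma\eta$ is, up to sign, the integral of $\eta$ over the torus swept out by $\gamma$ and $\gamma'$ from any point of the fibre. By Borel's theorem, we can choose this point to be fixed by the affine part of $\mathcal P_a$. Its orbit is then an abelian variety isogenous to the abelian part, and $\eta$ is ample on it. By (H2), the alternating form $\iota_{\gamma'}\iota_\gamma\eta$ has rank at least $2e$.

We can therefore choose loops $\gamma_i$ and classes $\xi_i\in H^1(h^{-1}(a))$, for $1\leq i\leq2e$, with $\iota_{\gamma_i}\xi_j=\delta_{ij}$. These operators satisfy the Clifford relations on $V$. Hence
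$$V=\wedge(\xi_1,\dots,\xi_{2e})\otimes\bigcap_i\ker\iota_{\gamma_i}.$$
Since $V$ lies in degrees $-e,\dots,e$, the second factor is $V_{-e}$. ∎

**4.1.3. Lemma.** *The Betti weights of $\tilde V_{-e}=V_{-e}$ are at least $-2e$.*

*Proof.* Consider the rational bilinear form
$$Q(v,v')=\langle v,\eta^ev'\rangle=\pm\langle v,\zeta\eta^ev'\rangle$$
on $V_{-e}$. This space is primitive, because $V_{e+2}=0$. By Saito's relative Hodge–Riemann relations [Sai], $Q$ is, up to sign, a polarization of its Dolbeault Hodge structure. That structure is dual to $V_e$ up to a Tate twist, so it has a single type $(k,k)$ by Lemma 2.2.2. Hence $Q$ is definite.

On the Betti side, $H^2(M_{\mathrm B})$ has weights at most $4$, as for any variety. If $v,v'\in W_{-2e-1}$, the product of $v$ with $\zeta\eta^ev'$ thus has weights at most
$$2(-2e-1)+2+4e=0.$$
The trace kills it, by §3.3.3. So $W_{-2e-1}V_{-e}$ is a rational isotropic subspace for a definite form, and is zero. ∎

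**4.1.4. Proposition.** *The Betti MHS on $\tilde V_\ell$ is pure of weight $2\ell$.*

*Proof.* By Lemma 4.1.2, $\tilde V_\ell$ is a quotient of
$$\mathcal H^1(\tilde K_{\mathbb Q})_a^{\otimes(\ell+e)}\otimes\tilde V_{-e}.$$
By Lemmas 3.3.4 and 4.1.3, its weights are at least $2(\ell+e)-2e=2\ell$. If $w$ is one of them, then $2-w$ is a weight of $\tilde V_{1-\ell}$, by (4.1). So $2-w\geq2(1-\ell)$, and $w=2\ell$. ∎

### 4.2. The global identity

**4.2.1. Theorem.** *Let $S$ be a stratum, $\mathcal L$ a local system on $S$ with finite monodromy, and $F=F(S,\mathcal L)$. For all $i$ and $\ell$,*
$$P_\ell H^i(M_{\mathrm{Dol}},F)=W_{2\ell}H^i(M_{\mathrm B},F)=W_{2\ell+1}H^i(M_{\mathrm B},F).$$

*Proof.* Each $\tilde K^w_F$ is a direct summand of a sum of shifted simple perverse sheaves, so it is itself such a sum. A simple summand in perverse degree $\ell$ with support $Z$ contributes a non-zero subspace of weight $w$ to $\tilde V_\ell\otimes\mathbb C$. Proposition 4.1.4 gives $w=2\ell$.

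Thus $\tilde K_F^w$ vanishes for odd $w$, and
$$ {}^p\tau_{\leq\ell}(\tilde K_F\otimes\mathbb C)=\bigoplus_{w\leq2\ell}\tilde K^w_F .$$
By Proposition 3.3.2(2), the required equalities hold on $H^*(M,F)\otimes H^*(\mathbb G_{\mathrm m})$. Both filtrations are compatible with the summand $H^*(M,F)\otimes1$, and we restrict to it. ∎

## 5. P=W for stacks

In this section, we show that the complexes $p_*\omega$ agree on the two sides, and are built from the sheaves $F(S,\mathcal L)$. Recall that $H^i(M,p_*\omega_{\mathcal M})=H^{\mathrm{BM}}_{-i}(\mathcal M)$.

### 5.1. The direct image of the dualizing complex

**5.1.1. Proposition.** *There is a canonical isomorphism $\Upsilon\colon p_*\omega_{\mathcal M_{\mathrm{Dol}}}\simeq p_*\omega_{\mathcal M_{\mathrm B}}$ of complexes on $M$, and these are constructible for the strata.*

*Proof.* Let $\mathcal K=p_*\omega_{\mathcal M_{\mathrm{Hod}}}[-2]$. By §2.1.2, its restriction to each fibre over $\mathbb A^1$ is the corresponding complex for that fibre. By the product description in §2.1.3, its cohomology sheaves are locally constant on each locus of constant type.

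Each line $s(\{x\}\times\mathbb C)$ lies in one such locus. Hence the cohomology sheaves of $s^*\mathcal K$ are constant on the fibres of $M\times\mathbb C\to M$. So $s^*\mathcal K$ is pulled back from $M$ [KS, Proposition 2.7.8]. Restrict to $\lambda=0$ and $\lambda=1$, and apply the Riemann–Hilbert isomorphism. ∎

**5.1.2. Lemma.** *For each local model, the MHS on $H^{\mathrm{BM}}_*([\mu^{-1}(0)/H])$ is Hodge–Tate.*

*Proof.* By duality, we may use compactly supported cohomology. By taking invariants, we may assume that $H$ is connected.

Computing Euler characteristics on each isotypic part of the adjoint local system gives
$$[T]=(2g-2)[\mathfrak g]+[\mathfrak h]+[\mathfrak h^*]$$
in the representation ring of $H$. So $T\simeq E\oplus E^*$, where $E=\mathfrak g^{\oplus(g-1)}\oplus\mathfrak h$. The isomorphism can be chosen symplectic, since an invariant symplectic form on a representation of a reductive group is unique up to isomorphism.

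Put $J=\{(v,\xi)\in E\times\mathfrak h:\xi v=0\}$. The hypersurface
$$\{(v,v^*,\xi)\in E\times E^*\times\mathfrak h:\langle v^*,\xi v\rangle=1\}$$
is an equivariant affine-space bundle over both $T\setminus\mu^{-1}(0)$ and $(E\times\mathfrak h)\setminus J$. Quotients of vector spaces by $H$ have Hodge–Tate cohomology. By the long exact sequences for these complements, it suffices to treat $[J/H]$.

In a Cartan subalgebra, consider the hyperplanes given by the roots and the non-zero weights of $E$. Stratify $J$ by the following data, up to conjugacy:

* the open flat $\mathfrak z^\circ$ containing the semisimple part of $\xi$;
* the orbit of the nilpotent part $\nu$ in the corresponding Levi subgroup $H'$.

There are finitely many pieces. Each piece of $[J/H]$ has a finite étale cover by
$$\mathfrak z^\circ\times[(E^{\mathfrak z})^\nu/Z_{H'}(\nu)].$$
Hyperplane complements, vector spaces and classifying stacks of affine groups all have Hodge–Tate cohomology. The lemma follows. ∎

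**5.1.3. Proposition.** *For $\mathcal M=\mathcal M_{\mathrm B}$ or $\mathcal M_{\mathrm{Dol}}$, the Hodge module ${}^p\mathcal H^j(p_*\omega_{\mathcal M})$ vanishes for odd $j$. For even $j$, it has the form*
$$\bigoplus_SF(S,\mathcal L_{S,j})(-j/2),$$
*where the $\mathcal L_{S,j}$ have finite monodromy.*

*Proof.* Both stacks are classical truncations of $0$-shifted symplectic stacks with affine diagonal and a good moduli space. For such a stack, $p_*\omega$ is pure, by Kinjo [Kin]; see also [BDIKP]. That is, ${}^p\mathcal H^j(p_*\omega)$ is pure of weight $j$, and $p_*\omega$ is the sum of its shifted perverse cohomology objects.

By Proposition 5.1.1, each ${}^p\mathcal H^j$ is therefore a sum of intersection complexes of polarizable variations of Hodge structure on the strata.

Scaling contracts the good moduli space of a local model to its origin. So the stalk of $p_*\omega$ at $x$ is the Borel–Moore homology in Lemma 5.1.2. Each of our variations is a summand of a cohomology sheaf of $p_*\omega$ along its stratum. It therefore has a single Hodge type $(k,k)$, and its polarization is definite.

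Its monodromy also preserves a lattice, since $p_*\omega$ is defined over $\mathbb Z$. Hence the monodromy is finite. The parity statement follows because the strata have even dimension. ∎

### 5.2. The stacky identity

Let $L$ be the filtration on $H^{\mathrm{BM}}_*(\mathcal M)$ induced by the perverse truncations of $p_*\omega$. By purity,
$$\mathrm{Gr}^L_jH^{\mathrm{BM}}_{-i}(\mathcal M)=H^{i-j}\bigl(M,{}^p\mathcal H^j(p_*\omega)\bigr).$$
On the Dolbeault side, this space carries the filtration $P$ of §2.2.1. On the Betti side, it carries the filtration induced by $W$.

**5.2.1. Theorem.** *Let $G$ be a connected complex reductive group, and $C$ a smooth projective curve of genus at least two. The isomorphism $\Upsilon$ preserves $L$. For all $i$, $j$ and $\ell$, it identifies*
$$P_\ell\,\mathrm{Gr}^L_jH^{\mathrm{BM}}_i(\mathcal M_{\mathrm{Dol}})=W_{j+2\ell}\,\mathrm{Gr}^L_jH^{\mathrm{BM}}_i(\mathcal M_{\mathrm B})=W_{j+2\ell+1}\,\mathrm{Gr}^L_jH^{\mathrm{BM}}_i(\mathcal M_{\mathrm B}).$$

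*Proof.* Perversity for complexes constructible along the strata depends only on the stratified topological space. So $\Upsilon$ preserves $L$ and identifies the perverse cohomology sheaves. Apply Theorem 4.2.1 to each summand in Proposition 5.1.3. The twist $(-j/2)$ raises weights by $j$. ∎

**5.2.2. The combined filtration.** Choose any splitting of $p_*\omega_{\mathcal M_{\mathrm B}}$ in the derived category of Hodge modules, and transport it by $\Upsilon$. Theorem 5.2.1 then gives an identity on the whole homology:
$$W_wH^{\mathrm{BM}}_*(\mathcal M_{\mathrm B})=\bigoplus_jP_{\lfloor(w-j)/2\rfloor}\,\mathrm{Gr}^L_jH^{\mathrm{BM}}_*(\mathcal M_{\mathrm{Dol}}).$$

**5.2.3. Curious hard Lefschetz.** Combining Theorem 5.2.1 with relative hard Lefschetz for $h$, we obtain isomorphisms, for all $\ell\geq0$,
$$\eta^\ell\colon\ \mathrm{Gr}^W_{j-2\ell}\,\mathrm{Gr}^L_jH^{\mathrm{BM}}_i(\mathcal M_{\mathrm B})\xrightarrow{\ \sim\ }\mathrm{Gr}^W_{j+2\ell}\,\mathrm{Gr}^L_jH^{\mathrm{BM}}_{i-2\ell}(\mathcal M_{\mathrm B}).$$

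## Appendix A. Proof of the comparison at infinity

This appendix proves Theorem 3.1.2. We pass from harmonic metrics to families of non-archimedean norms, and show that the limiting eigenvalues of the Higgs field depend only on the character of the limiting representation.

### A.1. Harmonic norms

**A.1.1. Definition.** Let $\mathbb K$ be a non-archimedean valued field containing $\mathbb C$, and $\rho\colon\pi_1(C)\to\mathrm{GL}(E)$ a representation over $\mathbb K$. Let $\tilde C^\circ$ be the preimage, in the universal cover $\tilde C$, of the complement of a finite subset of $C$.

A *harmonic norm* is an equivariant family of norms $\|\cdot\|_z$ on $E$, for $z\in\tilde C^\circ$, with the following property. Each point lies in a disc on which
$$\Bigl\|\sum_jc_jv_j\Bigr\|_z=\max_j|c_j|\,e^{u_j(z)}, \tag{A.1}$$
for some basis $(v_j)$ and harmonic functions $u_j$. We also require a uniform bound on $|du_j|$ over all these discs.

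We call the multiset $\{du_j\}$ the *spectrum* on the disc. Formula (A.1) extends a harmonic norm to any valued extension of $\mathbb K$.

**A.1.2. Lemma.** *Let $E'\subset E$ be a subrepresentation. The induced families on $E'$ and $E/E'$ are harmonic norms. They have the form (A.1) on the same discs, with the functions $u_j$ partitioned between them.*

*Proof.* Let $\nu$ generate $\det E'\subset\wedge^kE$, and put $\psi(z)=\log\|\nu\|_z$. On a disc,
$$\psi=\max_{|I|=k}\bigl(u_I+\log|\nu_I|\bigr),\qquad u_I=\sum_{j\in I}u_j,$$
where the $\nu_I$ are the Plücker coordinates. So $\psi$ is subharmonic and uniformly Lipschitz, and it extends subharmonically to $\tilde C$.

Deck transformations change $\psi$ by constants. Thus $dd^c\psi$ descends to an exact positive current on $C$, which must vanish. So $\psi$ is harmonic.

By the minimum principle, an index set $I$ attaining the maximum at one point of the disc attains it everywhere on the disc. Then $E'$ has a basis
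$$v'_j=v_j+\sum_{i\notin I}c_{ij}v_i,\qquad j\in I,$$
where $c_{ij}=\pm\nu_{I\cup\{i\}\setminus\{j\}}/\nu_I$. These satisfy $|c_{ij}|e^{u_i}\leq e^{u_j}$ on the disc. Replacing $v_j$ by $v'_j$ for $j\in I$ therefore preserves (A.1), which proves the lemma. ∎

**A.1.3. Proposition.** *Suppose that $\mathbb K$ is algebraically closed. Two harmonic norms on representations with the same character have the same spectrum, on any disc where both have the form (A.1).*

*Proof.* The representations have the same composition factors. By Lemma A.1.2, we may assume that they are equal. Call the two families $\|\cdot\|$ and $\|\cdot\|'$, with functions $u_j$ and $u'_j$.

For $b\in\mathbb R$, apply Lemma A.1.2 to the diagonal in $E\oplus E$. It shows that
$$\max(\|\cdot\|,\,e^b\|\cdot\|')$$
has the form (A.1) on the disc, with functions $u_j^b$ chosen among the $u_j$ and $u'_j+b$.

Fix $z,z'$ in the disc, and consider the multiset $\{u^b_j(z')-u^b_j(z)\}$. The sum of its $k$ largest elements is the logarithm of the operator norm of the identity of $\wedge^kE$, from the norm at $z$ to the norm at $z'$. So the multiset is continuous in $b$. It takes finitely many values, and is therefore constant.

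Letting $b\to\pm\infty$ gives $\{u_j(z')-u_j(z)\}=\{u'_j(z')-u'_j(z)\}$. This holds for all $z'$, and the functions are real analytic, so the spectra agree. ∎

### A.2. Limits of harmonic metrics

**A.2.1.** Consider an ultrafilter $u$ on a family of points $x\in M$, and a positive function $R\to\infty$ such that $R^{-1}\cdot h(x)\to a\in A$. All limits below are taken along $u$.

Let $\mathbb K$ be the ring of families of complex numbers of size $e^{O(R)}$, modulo those with $|c|^{1/R}\to0$. It is a non-archimedean valued field, with absolute value $\lim|c|^{1/R}$.

Fix a representation of $G$ of dimension $r$. Each $x$ gives a harmonic bundle of rank $r$, with Higgs field $\varphi$ and flat connection $D=\nabla+\varphi+\varphi^\dagger$.

Simpson's main estimate bounds $\sup|\varphi|$ by a constant times one plus the largest norm of an eigenvalue of $\varphi$; see [Moc, Proposition 2.1]. So $|\varphi|=O(R)$. For a non-zero flat section $v$,
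$$d\log|v|=-2\operatorname{Re}\langle\varphi v,v\rangle/|v|^2=O(R). \tag{A.2}$$

Identify flat sections on $\tilde C$ with $\mathbb C^r$, using an orthonormal frame at a base point. By (A.2), the monodromy defines a representation on $\mathbb K^r$. The limits $\|v\|_z=\lim|v(z)|^{1/R}$ form an equivariant family of norms on it.

**A.2.2. Proposition.** *This family is a harmonic norm. Its spectrum is $\{-2\operatorname{Re}\lambda_j\}$, where the $\lambda_j$ are the eigenvalue $1$-forms of $a$ in the chosen representation.*

*Proof.* Away from finitely many points of $C$, the distinct eigenvalues of $a$ are locally holomorphic forms $\mu_\alpha\,dz$ that do not meet. Work near such a point, and write $\varphi=f\,dz$ and $\Theta=f/R$.

Let $\pi_\alpha$ be the spectral projection for the eigenvalues of $\Theta$ near $\mu_\alpha$. It is holomorphic. By Cauchy's formula, it is a polynomial in $\Theta$ with bounded coefficients.

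For any holomorphic endomorphism $\beta$ commuting with $f$, Hitchin's equation gives
$$\partial_z\partial_{\bar z}|\beta|^2=|\nabla_z\beta|^2+|[f^\dagger,\beta]|^2. \tag{A.3}$$

*Step 1. The projections are almost flat.* For $\pi=\pi_\alpha$, put
$$y=|\pi|^2-\operatorname{rank}\pi=\tfrac12|\pi-\pi^\dagger|^2.$$
Writing $\pi$ in block form shows that $|\pi-\pi^\dagger|\leq|[\pi^\dagger,\pi]|$. Since $\pi^\dagger$ is a polynomial in $\Theta^\dagger$ with bounded coefficients, the right-hand side is $O(|[\Theta^\dagger,\pi]|)$. Thus (A.3) gives $\partial_z\partial_{\bar z}y\geq cR^2y$, for a constant $c>0$.

The function $y$ is bounded. Comparison with hyperbolic cosines shows that it decays exponentially in $R$ on a smaller neighbourhood. We have
$$D\pi=\nabla_z\pi\,dz+[f^\dagger,\pi]\,d\bar z.$$
Integrating (A.3) against a cut-off function, and shrinking again, we obtain $\|D\pi_\alpha\|_{L^2}\leq e^{-\varepsilon R}$ for some $\varepsilon>0$.

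*Step 2. The Higgs field is almost scalar on each block.* Integrating (A.3) for $\beta=f$ gives $\|[\Theta^\dagger,\Theta]\|_{L^2}=O(R^{-1})$. A normal matrix is the sum of its eigenvalues times its spectral projections. By compactness,
$$\Theta-\sum_\alpha\mu_\alpha\pi_\alpha\longrightarrow0$$
in measure.

*Step 3. Flat approximations.* Take a disc of radius $\delta$, and a flat frame orthonormal at its centre. By (A.2), the harmonic and constant metrics differ there by a factor of at most $e^{C_1\delta R}$, with $C_1$ independent of $\delta$. Choose $\delta$ with $5C_1\delta<\varepsilon$.

By Step 1 and the Poincaré and Chebyshev inequalities, the matrix of $\pi_\alpha$ is within $e^{(3C_1\delta-\varepsilon)R}$ of its mean, outside a set of measure $o(1)$. Call the remaining points *good*. After discarding a further set of measure $o(1)$, the convergence in Step 2 is uniform on the good points.

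Choose a good point $z_0$, and extend the $\pi_\alpha(z_0)$ to flat projections $\Pi_\alpha$. At good points, in the harmonic metric,
$$|\pi_\alpha-\Pi_\alpha|=O\bigl(e^{(5C_1\delta-\varepsilon)R}\bigr)=o(1).$$

*Step 4. The limiting norms.* Let $u_\alpha$ be a primitive of $-2\operatorname{Re}(\mu_\alpha dz)$ with $u_\alpha(z_0)=0$. For a non-zero flat section $v\in\operatorname{im}\Pi_\alpha$, consider
$$R^{-1}\log|v|-u_\alpha.$$
By (A.2), its gradient is bounded, and tends to zero on the good points, uniformly in $v$. So its oscillation on the disc tends to zero.

Choose bases of the spaces $\operatorname{im}\Pi_\alpha$ that are orthonormal at $z_0$, and let $(v_j)$ be their union. The $\Pi_\alpha$ are bounded at good points. Hence, at those points,
$$\Bigl|\sum_jc_jv_j\Bigr|=e^{o(R)}\max_j|c_j|\,e^{Ru_{\alpha(j)}}.$$
The good points become dense, so (A.2) extends this estimate to the whole disc. Taking limits gives (A.1). ∎

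### A.3. Proof of the theorem

**A.3.1. Infinite limits.** We first show that $a(u)\neq\infty$ if and only if $|f|_u<\infty$ for all $f\in\mathbb C[M_{\mathrm B}]$.

If $a(u)\neq\infty$, then (A.2), applied to a faithful representation, bounds the monodromy of each generator by $e^{O(R)}$. So every $|f|_u$ is finite.

Conversely, suppose that every $|f|_u$ is finite but $a(u)=\infty$. Apply §A.2 with the larger scale $R'=|h(x)|$. The limit $a'$ has norm $1$, and every $f\in\mathbb C[M_{\mathrm B}]$ now has absolute value at most $1$ in $\mathbb K$.

Enlarge $\mathbb K$ to be algebraically closed and spherically complete. All eigenvalues of the limiting monodromy have absolute value at most $1$, so each composition factor has bounded traces. By Burnside's theorem it has bounded image, and hence preserves a norm. Norms over such a field are diagonalizable [BGR, §2.4.4].

The semisimplification thus has a constant harmonic norm, whose spectrum is zero. Propositions A.1.3 and A.2.2 show that all eigenvalues of $a'$ in a faithful representation vanish. So $a'=0$, a contradiction.

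**A.3.2. Proof of Theorem 3.1.2.** By §A.3.1, we may assume that $a(u)$ and $a(u')$ both lie in $A$. Let $\mathbb K$ and $\mathbb K'$ be the corresponding fields.

The maps from $\mathbb C[M_{\mathrm B}]$ to these fields induce the same seminorm, so their images generate isometric subfields. Embed $\mathbb K$ and $\mathbb K'$ in a common algebraically closed valued field, compatibly on these subfields.

For every representation of $G$, the two limiting representations of $\pi_1(C)$ now have the same character. By Propositions A.1.3 and A.2.2, the eigenvalue forms of $a(u)$ and $a(u')$ have the same real parts on a disc. They are holomorphic, so the characteristic polynomials agree on all of $C$.

Traces of powers in the representations of $G$ span $\mathbb C[\mathfrak g]^G$. Hence $a(u)=a(u')$. ∎
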